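\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[matrix,arrow]{xy}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rd}{rd}

\title[Ramification of fields of moduli]{Wild ramification in fields of moduli and fields of stable reduction}
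\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Fontaine's ramification bound to \'etale covers with arbitrary finite monodromy group. The bound applies to the field of moduli of the cover and to its $\ell$-adic cohomology, and it is optimal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Fon}, Fontaine bounds the ramification at $p$ of the field generated by the $p^n$-torsion of an abelian variety with good reduction. This is a statement about fields of definition of abelian \'etale covers. Much less is known for non-abelian covers, even for $G$-Galois covers of $\PP^1\setminus\{0,1,\infty\}$. Let $p^n$ be the order of a Sylow $p$-subgroup of $G$. The field of moduli of such a cover is unramified at $p$ if $n=0$ (Beckmann \cite{Bec}), and at most tamely ramified if $n=1$ (Wewers \cite{Wew}, following Raynaud \cite{Ray}). When the Sylow subgroup is \emph{cyclic}, Obus proved that the $n$-th ramification groups in the upper numbering vanish, provided that $G$ is $p$-solvable \cite{Ob1}, or under further hypotheses when the normalizer of the Sylow subgroup acts through an involution \cite{Ob2}. These results rest on an analysis of the stable reduction. As far as we know, the general case has remained open. The field of stable reduction has likewise been studied for special groups: see \cite{CM}, \cite{LM}, \cite{Ob1}.

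In this article we prove that Fontaine's bound holds for all finite groups, over bases of any dimension. In particular, the conclusion of Obus holds for every $G$. The same bound controls the $\ell$-adic cohomology of the cover, and hence the field of stable reduction in the case of curves. No model of the cover enters the proof.

We fix some notation. Let $K$ be a finite extension of $\Q_p$ with uniformizer $\pi$. Let $v$ be the valuation with $v(\pi)=1$, and put $e=v(p)$. We write $\Gamma_K=\Gal(\Kb/K)$, and $\Gamma_K^u$ for the ramification groups in the upper numbering of \cite{Ser}, so that $\Gamma_K^0$ is the inertia group.

Let $U$ be a smooth geometrically connected variety over $K$, and let $x\in U(K)$. We consider two cases (see \ref{sec-models} for the definitions).
\begin{itemize}
\item \emph{The good case}: $U$ is the generic fibre of the complement of a relative strict normal crossings divisor in a smooth proper $\OO_K$-scheme, and $x$ extends to an $\OO_K$-point of this complement. We put $\varepsilon=1$.
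\item \emph{The semistable case}: $U$ has a strictly semistable compactification over $\OO_K$, and $x$ is arbitrary. We put $\varepsilon=0$.
\end{itemize}
A suitable point $x$ always exists after an unramified extension of $K$, which does not change the groups $\Gamma_K^u$ for $u\geq 0$.

For a finite group $G$, let $n_p(G)$ be the least $n\geq0$ such that the subgroups of index at most $p^n$ of a Sylow $p$-subgroup of $G$ have trivial intersection. Equivalently, the Sylow subgroup acts faithfully on a set whose orbits have at most $p^n$ elements. Thus $p^{n_p(G)}$ divides $|G|$, and $p^{n_p(G)}\leq D$ if $G$ embeds in a product of copies of $\mathfrak S_D$.

\begin{thm}\label{thm-intro}
Let $n\geq1$, and let $V\to U_{\Kb}$ be a finite \'etale cover whose monodromy group $G$ satisfies $n_p(G)\leq n$. Put
$$u_0=e\Big(n+\frac1{p-1}\Big)-\varepsilon,$$
and let $L\subseteq\Kb$ be the subfield fixed by all $\Gamma_K^u$ with $u>u_0$.
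\begin{enumerate}
\item The cover $V$ has a unique model $V_L\to U_L$ in which all points above $x$ are $L$-rational. Every morphism between two such covers is defined over $L$.
\item For this model, $\Gal(\Kb/L)$ acts trivially on $\HH^i(V,\Z/m)$ for all $i$ and all $m$ prime to $p$.
\item If $U$ is a curve, the smooth compactification of $V_L$ has semistable reduction over a finite subextension of $L/K$, and its points at infinity are $L$-rational.
\end{enumerate}
\end{thm}

\begin{rem}
The value of $u_0$ is optimal for all $K$ and $n$, in both cases (see \ref{ex-sharp}). It can be improved for particular bases and groups: we do not recover the tameness theorem of \cite{Wew}.
\end{rem}

\begin{ex}[\ref{ex-three}]
Let $G$ be any finite group, and let $p^n$ be the exact power of $p$ dividing $|G|$. The $n$-th ramification groups above $p$ vanish in the Galois closure of the field of moduli of every three-point $G$-cover.
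\end{ex}

\begin{ex}[\ref{ex-disc}]
The fields of moduli of all Belyi maps of degree at most $D$ lie in a single number field $F_D$ whose root discriminant satisfies
$$\log\rd(F_D)=\log\operatorname{lcm}(1,\dots,D)+O(\log D)\sim D .$$
\end{ex}

\begin{ex}[\ref{ex-branch}]
A cover of $\PP^1_{\Kb}$ of degree less than $p^{n+1}$ whose branch points are $K$-rational is defined, and has semistable reduction, over an extension whose ramification breaks are at most $e(n+\frac1{p-1})$. The bound depends neither on the number of branch points nor on their position.
\end{ex}

We now turn to towers. The following statement is an analogue, for covers and their cohomology, of one of the inclusions in Sen's theorem on $p$-adic Lie extensions \cite{Sen}. The local system is not assumed to descend to a finite extension of $K$.

\begin{thm}\label{thm-tower}
Let $\mathbb L$ be a $\Z_p$-local system of rank $h$ on $U_{\Kb}$. For $N\geq1$, let $V\to U_{\Kb}$ be the cover of bases of $\mathbb L/p^N$. The conclusions of Theorem \ref{thm-intro} hold for $V$ with $u_0=e(N+h+2)-\varepsilon$.
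\end{thm}

Let us describe the proof. An estimate for the norm of a derivation shows that $V$ is trivial on every polydisc of radius $|\pi|^a$ in $U$, as soon as $a>e(n+\frac1{p-1})$. This radius was found by Dwork and Robba \cite{DR} for algebraic functions of one variable. So $V$ should only depend on the points of $U$ modulo $\pi^a$, and these do not change when the untilt of a perfectoid ring is moved by $\pi^a$.

To use this, we construct a connected diamond $T$ with a point $t_\sigma$ for each $\sigma\in\Gamma_K^u$. It carries two untilts, which are congruent modulo $\pi^{u+1}$. They give two copies $\cU_1$, $\cU_2$ of $U$ over $T$, and the pairs of congruent points form a correspondence:
$$\xymatrix{&\cZ\ar[ld]_{q_1}\ar[rd]^{q_2}&\\ \cU_1&&\cU_2}$$
The fibres of $q_1$ are polydiscs of radius $|\pi|^{u+\varepsilon}$. We can therefore transport $V$ from $\cU_2$ to $\cU_1$, and obtain a family of covers of $U$ whose fibre at $t_\sigma$ is the conjugate $\sigma^*V$. In characteristic $0$ such a family is constant. Cohomology classes are transported in the same way.

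The description of ramification groups by discs, on which $T$ is built, is that of \cite{Del}, \cite{Fon} and \cite{AS}. Witt vectors are used to bound the ramification of torsion semistable representations in \cite{Hat} and \cite{CL}. Families of untilts come from \cite{FF} and \cite{Sch}.

\section{Covers of polydiscs}

\subsection{Notation}
In this section $C'$ is a complete algebraically closed extension of $\Q_p$. We put $\lambda=|p|^{1/(p-1)}$ and $A=C'\langle w_1,\dots,w_d\rangle$. For $\delta\in|p|^{\Q}$ with $\delta\leq1$, we let $\BB(\delta)$ be the closed polydisc of radius $\delta$ centred at $0$. Finite \'etale covers of $\BB(1)$ are the same as finite \'etale $A$-algebras.

Let $F$ be the completion of the fraction field of $A$ for the Gauss norm. Let $\overline F$ be an algebraic closure, and $F_0\subseteq\overline F$ the maximal unramified extension of $F$. The value group of $F$ is divisible, so $F_0$ has no nontrivial tame extension. Hence $\Gal(\overline F/F_0)$ is a pro-$p$ group.

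\subsection{Derivations}
We say that a derivation $\partial$ of a valued field has \emph{norm at most $c$} if $|\partial f|\leq c|f|$ for all $f$. The derivations $\partial_i=\partial/\partial w_i$ extend to derivations of norm at most $1$ on $F$, and then uniquely to $\overline F$.

They still have norm at most $1$ on $F_0$. Indeed, a finite unramified extension of $F$ has an orthonormal basis $1,y,\dots,y^{s-1}$, where the minimal polynomial $P$ of $y$ is integral and $|P'(y)|=1$. Differentiating $P(y)=0$ gives $|\partial_iy|\leq1$.

The next lemma is a form of the classical bound on the different; compare \cite{CTT}.

\begin{lem}\label{lem-der}
Let $M/F_0$ be an extension of degree $p^n$. The $\partial_i$ have norm at most $|p|^{-n}$ on $M$.
\end{lem}

\begin{proof}
The extension is a tower of $n$ cyclic extensions of degree $p$. Let $M_2/M_1$ be one step of the tower, and suppose that $\partial$ has norm at most $c$ on $M_1$. We show that it has norm at most $c/|p|$ on $M_2$.

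Write $M_2=M_1(y)$ with $y^p\in M_1$. Polynomials of degree less than $p$ split over $M_1$, because its absolute Galois group is pro-$p$. So $M_2^\times$ is generated by $M_1^\times$, by $y$, and by the elements $z-1$ with $z\in yM_1^\times$. Since $f\mapsto\partial f/f$ is a homomorphism, it suffices to treat these generators.

For $z\in yM_1^\times$ put $b=z^p\in M_1$. Then
$$\partial z=\frac{z\,\partial b}{p\,b},\qquad\text{so}\qquad |\partial z|\leq\frac{c}{|p|}|z| .$$
This settles the case of $y$. It also settles the case of $z-1$ when $|z-1|\geq1$, for then $|z|\leq|z-1|$. If $|z-1|<1$, we have $|z|=|b|=1$ and
$$|\partial b|=|\partial(b-1)|\leq c|b-1|\leq c|z-1| .$$
Hence $|\partial(z-1)|\leq c|p|^{-1}|z-1|$.
\end{proof}

\subsection{Finite covers}

\begin{prop}\label{prop-split}
Let $B$ be a finite \'etale $A$-algebra whose monodromy group embeds in a finite group $G$. Assume one of the following:
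\begin{enumerate}
\item $n_p(G)\leq n$;
\item $p=2$, $n\geq 2$, and the Sylow $2$-subgroups of $G$ are generalized quaternion of order $2^{n+1}$.
\end{enumerate}
Then the cover is trivial on $\BB(\delta)$ for all $\delta<|p|^n\lambda$.
\end{prop}

\begin{proof}
Let $M\subseteq\overline F$ be generated over $F_0$ by the images of all $A$-algebra maps $\iota:B\to\overline F$. The group $\Gal(M/F_0)$ embeds in a Sylow $p$-subgroup $P$ of $G$. We claim that $M$ lies in a compositum of extensions of $F_0$ of degree at most $p^n$.

In case (1) this follows from the definition of $n_p$. In case (2), let $Z\subseteq P$ be cyclic of index $2$, and form $\widetilde P=P\times_{P/Z}\Z/4$. Every quadratic character of $\Gal(\overline F/F_0)$ lifts to $\Z/4$ by Kummer theory. So $\Gal(\overline F/F_0)\to P$ lifts to $\widetilde P$. For $y\in P\setminus Z$, the subgroups $Z\times\{0\}$ and $\langle(y,1)\rangle$ of $\widetilde P$ have indices $4$ and $2^n$, and trivial intersection. Thus $n_2(\widetilde P)\leq n$, which proves the claim.

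Consider the set of $f\in\overline F$ for which there is a constant $c_f$ with
\begin{equation}\label{eq-growth}
|\partial^\alpha f|\leq c_f\,|p|^{-n|\alpha|}\qquad\text{for all }\alpha\in\Z_{\geq0}^d .
\end{equation}
It is a ring by the Leibniz rule. By Lemma \ref{lem-der} it contains every extension of $F_0$ of degree at most $p^n$. It therefore contains $M$.

The $\partial_i$ extend uniquely to commuting derivations of $B$, and they commute with each $\iota$. Let $y:B\to C'$ be a point above the origin. For $f\in B$, the characteristic polynomial of $f$ has coefficients in $A$ and has the $\iota(f)$ as roots. Its specialization at $w=0$ vanishes at $f(y)$. It follows that $|f(y)|\leq\max_\iota|\iota(f)|$.

We apply this inequality to $\partial^\alpha f$. By \eqref{eq-growth} and the bound $|\alpha!|\geq\lambda^{|\alpha|}$, the series
$$\sum_\alpha\frac{(\partial^\alpha f)(y)}{\alpha!}\,w^\alpha$$
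converges on $\BB(\delta)$. These series define a map of $A$-algebras $B\to\OO(\BB(\delta))$, that is, a section through $y$. There is such a section for every $y$, so the cover is trivial on $\BB(\delta)$.
\end{proof}

\subsection{Local systems}

\begin{prop}\label{prop-ls}
Let $\rho:\pi_1(\Spec A)\to\mathrm{GL}_h(\Z_p)$ be continuous and let $N\geq1$. Then $\rho$ is trivial modulo $p^N$ on $\BB(\delta)$ for all $\delta<|p|^{N+h+2}$.
\end{prop}

\begin{proof}
The orbits of a $p$-subgroup of $\mathrm{GL}_h(\mathbb F_p)$ on $\mathbb F_p^h$ have at most $p^{h-1}$ elements. By Proposition \ref{prop-split}, $\rho$ is trivial modulo $p$ on every $\BB(\delta_0)$ with $\delta_0<|p|^{h-1}\lambda$.

Fix an isomorphism $\Z_p(1)\simeq\Z_p$. A Tate algebra is factorial. So on a polydisc every character with values in $\Z/p^k$ is the Kummer class of a unit $f$ with $f(0)=1$. Such a unit satisfies $|f-1|<1$ in the supremum norm, and multiplying the radius by $\gamma\leq 1$ multiplies $|f-1|$ by at most $\gamma$. Call $f$ \emph{small} if $|f-1|<\lambda$. Consider the following condition on a polydisc.
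\begin{itemize}
\item[$(H_k)$] We have $\rho\equiv1\bmod p^k$, and the entries of the homomorphism $c_k=(\rho-1)/p^k\bmod p^k$ are Kummer classes of small units.
\end{itemize}
The condition $(H_1)$ holds on $\BB(\lambda\delta_0)$.

Suppose that $(H_k)$ holds, and let $f$ be the small unit attached to an entry of $c_k$. Multiply the radius by $|p|$. Then $f=f_1^p$ with $f_1=\exp(p^{-1}\log f)$ small. Hence $\rho\equiv1\bmod p^{k+1}$, and the corresponding entry of $c_{k+1}$ is the class of $f_1f_2^{p^{k-1}}$ for a unit $f_2$ with $f_2(0)=1$. Multiply the radius further by $\lambda^{p^{1-k}}$. Then $|f_2-1|<\lambda^{p^{1-k}}$, so $f_2^{p^{k-1}}$ is small and $(H_{k+1})$ holds.

Since $\sum_{k\geq1}p^{1-k}\leq2$, the representation $\rho$ is trivial modulo $p^N$ on $\BB(|p|^{N-1}\lambda^3\delta_0)$. The proposition follows because $\lambda\geq|p|$.
\end{proof}

\section{Ramification of covers}

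\subsection{Models and polydiscs}
Let $C$ be the completion of $\Kb$, and let $d=\dim U$. For rational $a>0$, the symbol $\pi^a$ denotes any element of $C$ of valuation $a$.

\subsubsection{Models}\label{sec-models}
A \emph{strictly semistable compactification} of $U$ is a proper flat $\OO_K$-scheme $\cX$ containing $U$ as a dense open subscheme, whose special fibre is covered by \emph{charts}. A chart is an affine open $\cW\subseteq\cX$ with an \'etale map
$$\cW\to\Spec\OO_K[t_0,\dots,t_d]/(t_0\cdots t_r-\pi),\qquad 0\leq r\leq d,$$
such that $\cW\cap U$ is the locus where $t_0\cdots t_d$ is invertible. Some of the $t_j$ may be units on $\cW$.

The good case is the case where we can take $r=0$ throughout and where $t_1(x),\dots,t_d(x)$ are units in a chart containing the closure of $x$. In that case we only use charts with $r=0$.

The local rings of a chart are regular, and in each of them $t_j$ is a unit or a prime element. So, locally on the intersection of two charts, each coordinate $t'_j$ of the second is a unit times a monomial in $t_0,\dots,t_d$. In the good case, $t_0=\pi$ does not occur in these monomials for $j\geq1$.

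\subsubsection{Polydiscs}
Let $(R,R^+)$ be a perfectoid Huber pair over $(C,\OO_C)$, and let $y\in U^{\an}(R,R^+)$. Since $\cX$ is proper, $y$ comes, locally on $\Spa(R,R^+)$, from a point of $\cW(R^+)$ with all $t_j(y)\in R^\times$. Assume that it does so globally.

Let $a>0$ be rational. By Hensel's lemma there is a unique point of $\cW(R^+\langle w_1,\dots,w_d\rangle)$ congruent to $y$ modulo $\pi^a$ and with coordinates
$$t_j=t_j(y)(1+\pi^aw_j)\quad(1\leq j\leq d),\qquad t_0=t_0(y)\prod_{j=1}^r(1+\pi^aw_j)^{-1}.$$
It is a section of the \'etale map $(t_1,\dots,t_d):(\cW\cap U)^{\an}_R\to(\mathbb G_m^d)^{\an}_R$ over an affinoid open. It therefore identifies the closed unit polydisc over $R$ with an open subspace
$$\Delta_a(y)\subseteq U_R^{\an}.$$
A point $y'$ lies in $\Delta_a(y)$ if and only if it is congruent to $y$ modulo $\pi^a$ and $t_j(y')/t_j(y)\equiv1\bmod\pi^a$ for all $j$. This description does not depend on the chart.

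\subsection{Split covers}

\begin{defi}
A finite \'etale cover $V\to U_{\Kb}$ is \emph{$a$-split} if it is trivial on $\Delta_a(y)$ for every complete algebraically closed extension $C'/C$ and every $y\in U(C')$.
\end{defi}

Let $V_x$ be the fibre of $V$ at $x$. A \emph{framed cover} is a finite \'etale cover together with an identification of its fibre at $x$ with the set $V_x$. Put $\Pi=\pi_1(U_{\Kb},x)$. Framed covers have no nontrivial automorphisms, and they are classified by the continuous homomorphisms $\Pi\to\mathfrak S(V_x)$. For $\sigma\in\Gamma_K$, the conjugate $\sigma^*V=V\otimes_{\Kb,\sigma}\Kb$ is framed by means of the projection $\sigma^*V\to V$.

\begin{thm}\label{thm-split}
Let $u>0$ be rational and put $a=u+\varepsilon$. Let $V$ be an $a$-split cover, and let $\sigma\in\Gamma_K^u$.
\begin{enumerate}
\item There is an isomorphism of framed covers $f_\sigma:V\to\sigma^*V$.
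\item The composite of $f_\sigma$ with the projection $\sigma^*V\to V$ acts trivially on $\HH^i(V,\Z/m)$ for all $i$ and all $m$ prime to $p$.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem-implies}
Theorem \ref{thm-split} implies Theorems \ref{thm-intro} and \ref{thm-tower}. It also implies Theorem \ref{thm-intro} with the hypothesis $n_p(G)\leq n$ replaced by condition \textup{(2)} of Proposition \ref{prop-split}.
\end{lem}

\begin{proof}
Let $u>u_0$ be rational and $a=u+\varepsilon$. For $0<b<a$, the space $\Delta_a(y)$ is the polydisc of radius $|\pi|^{a-b}$ inside the unit polydisc $\Delta_b(y)$. Taking $b$ small, Propositions \ref{prop-split} and \ref{prop-ls} show that $V$ is $a$-split.

The point $x$ gives a decomposition $\pi_1(U,x)=\Pi\rtimes\Gamma_K$. By part (1) of Theorem \ref{thm-split}, the monodromy $\rho:\Pi\to\mathfrak S(V_x)$ is fixed by $\Gamma_K^u$. The union of these groups is dense in $\Gal(\Kb/L)$. So $\rho$ extends to a homomorphism on $\Pi\rtimes\Gal(\Kb/L)$ which is trivial on the second factor. This extension is the required model, and it is clearly unique and functorial. Its descent isomorphisms are the $f_\sigma$. This proves statements (1) and (2).

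Suppose that $U$ is a curve. Each component of $V$ contains a point above $x$, so it is defined over $L$, and we may assume $V$ connected. Let $Y$ be its smooth compactification and let $m\geq3$ be prime to $p$. We have an exact sequence
$$0\to\HH^1(Y,\mu_m)\to\HH^1(V,\mu_m)\to(\Z/m)^{Y\setminus V}\xrightarrow{\ \deg\ }\Z/m .$$
The field $L$ contains $\mu_m$. Hence the $m$-torsion of the Jacobian of $Y$ is rational over a finite subextension of $L/K$, which we take large enough that $Y$ has a rational point. Over this field the Jacobian has semistable reduction by Raynaud's criterion \cite[IX, 4.7]{SGA7}. So does $Y$, by \cite[Thm.~2.4]{DM} in genus at least $2$ and directly in genus $0$ and $1$. Finally, $\Gal(\Kb/L)$ fixes all divisors of degree zero on $Y\setminus V$ modulo $m$. It therefore fixes every point of $Y\setminus V$.
\end{proof}

\subsection{Examples}

\subsubsection{Three-point covers}\label{ex-three}
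Take $U=\PP^1\setminus\{0,1,\infty\}$ over $\Q$. At every prime $p$ we are in the good case, with $K/\Q_p$ unramified. A three-point $G$-cover is a surjection $\Pi\to G$ up to conjugation. Its field of moduli is the fixed field of its stabilizer in $\Gal(\overline\Q/\Q)$.

\begin{coro}\label{coro-three}
Let $G$ be a finite group. Let $M/\Q$ be the Galois closure of the field of moduli of a three-point $G$-cover, and let $\Gamma^u\subseteq\Gal(M/\Q)$ be the ramification groups at a prime above $p$.
\begin{enumerate}
\item If $p$ divides $|G|$, then $\Gamma^u=1$ for $u>n_p(G)-1+\frac1{p-1}$.
\item If $p^n$ is the exact power of $p$ dividing $|G|$, then $\Gamma^n=1$.
\end{enumerate}
\end{coro}

\begin{proof}
Part (1) is Theorem \ref{thm-intro}(1), applied to all conjugates of the cover and to their automorphisms.

In part (2), the case $n=0$ is Beckmann's theorem. If $n\geq1$ and $p$ is odd, use part (1). Let $p=2$, and let $P$ be a Sylow $2$-subgroup. If $P$ has two subgroups of order $2$, then $n_2(G)\leq n-1$ and part (1) applies again. Otherwise $P$ is generalized quaternion or cyclic. In the quaternion case, Lemma \ref{lem-implies} gives $\Gamma^u=1$ for $u>n-1$. In the cyclic case, $G$ has a normal $2$-complement by Burnside's theorem. It is then $2$-solvable with cyclic Sylow subgroup, and the statement is the main theorem of \cite{Ob1}.
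\end{proof}

\subsubsection{Root discriminants}\label{ex-disc}
We keep $U=\PP^1\setminus\{0,1,\infty\}$. For $D\geq2$, let $\Pi_D$ be the quotient of $\Pi$ by the intersection of its open subgroups of index at most $D$. It is a finite group. Let $F_D$ be the fixed field of the kernel of $\Gal(\overline\Q/\Q)\to\mathrm{Out}(\Pi_D)$. This field contains the field of moduli of every Belyi map of degree at most $D$. We write $\rd(M)=|\mathrm{disc}(M)|^{1/[M:\Q]}$.

\begin{coro}
Put $m_D=\operatorname{lcm}(1,\dots,D)$ and $c_D=\prod_{p\leq D}p^{1/(p-1)}$. Then
$$m_D/c_D\leq\rd(F_D)<m_D\,c_D .$$
\end{coro}

\begin{proof}
The field $F_D$ is the field of moduli of the cover $\Pi\to\Pi_D$, and $\Pi_D$ embeds in a product of copies of $\mathfrak S_D$. So $F_D$ is unramified at $p>D$, and $p^{n_p(\Pi_D)}$ divides $m_D$. For $p\leq D$, the exponent of $p$ in $\rd(F_D)$ is
$$\int_{-1}^\infty\Big(1-\frac1{|\Gamma^u|}\Big)\,du$$
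by \cite[IV, Prop.~4]{Ser}. By Corollary \ref{coro-three}, it is less than $n_p(\Pi_D)+\frac1{p-1}$. This gives the upper bound.

The group $\Pi_D$ surjects onto $\Pi^{\mathrm{ab}}/m_D\simeq\mu_{m_D}^2$. Hence $F_D$ contains $\Q(\mu_{m_D})$, whose root discriminant is $m_D/c_D$.
\end{proof}

Mertens' estimate gives $\log c_D=\log D+O(1)$, and the prime number theorem gives $\log m_D\sim D$. This yields the formula of the introduction.

\subsubsection{Rational branch points}\label{ex-branch}
Let $U$ be the complement of a finite subset of $\PP^1(K)$. Starting from $\PP^1_{\OO_K}$, blow up the closed points where the closures of two of these points meet, and repeat. The centres are rational smooth points of the special fibre, and the process stops after finitely many steps. The result is a strictly semistable compactification of $U$. So Theorem \ref{thm-intro} applies with $\varepsilon=0$.

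\subsubsection{Optimality}\label{ex-sharp}
Let $U=E$ be an elliptic curve, let $x=0$, and let $V$ be the cover given by multiplication by $p^n$. Theorem \ref{thm-intro}(1) says that $E[p^n]\subseteq E(L)$. In the good case this is Fontaine's bound.

Recall that the largest ramification break of the splitting field of an Eisenstein polynomial $P$ with a root $\alpha$ is
$$v(P'(\alpha))+\max_{\alpha'\neq\alpha}v(\alpha-\alpha')-1,$$
where $\alpha'$ runs over the other roots (see the appendix of \cite{Del}). We work over the completed maximal unramified extension of $K$.

If $E$ has good ordinary reduction and its Serre--Tate parameter $q$ satisfies $v(q-1)=1$, the $p^n$-torsion field splits $(1+z)^{p^n}-q$. The largest break of this polynomial is $e(n+\frac1{p-1})-1$. If $E$ is the Tate curve with parameter $\pi^s$, where $s\geq2$ is prime to $p$, the $p^n$-torsion field splits $z^{p^n}-\pi$. The largest break of this polynomial is $e(n+\frac1{p-1})$. So $u_0$ cannot be lowered in either case.

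\subsection{Proof of the theorem}
We now prove Theorem \ref{thm-split}. We fix $u$, $a=u+\varepsilon$ and an $a$-split cover $V$. We put $\Lambda=\Z/m$ with $m$ prime to $p$.

\subsubsection{Preliminary results}
We identify an analytic adic space with its diamond. This changes neither its topological space nor its \'etale and finite \'etale sites \cite[Lemma~15.6]{Sch}. We use the following facts from \cite{Sch}.
\begin{itemize}
\item[(D1)] Every spatial diamond receives a surjection from a strictly totally disconnected perfectoid space $S$, and surjections of diamonds are quotient maps on topological spaces. Such an $S$ is affinoid, and its \'etale covers split. Its connected components are geometric points $\Spa(C',C'^+)$, each the limit of its open and closed neighbourhoods (\S\S7 and 11).
\item[(D2)] A cofiltered limit of spatial diamonds is spatial. Its topological space is the limit of the topological spaces, and its category of finite \'etale covers is the colimit of the corresponding categories (11.22, 11.23).
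\item[(D3)] Finite \'etale covers satisfy descent for the $v$-topology (9.7).
\item[(D4)] For a quasi-compact and quasi-separated map $q$ of locally spatial diamonds, the sheaves $\mathrm R^iq_*\Lambda$ commute with base change (16.10).
\end{itemize}
We also use two facts from rigid geometry.
\begin{itemize}
\item[(R1)] For a complete algebraically closed extension $C'/C$, finite \'etale covers of $U_{C'}^{\an}$ and of $U_{C'}$ form equivalent categories \cite[Thm.~3.1]{Lut}. They are classified by $\Pi$, which is topologically finitely generated and invariant under extension of the algebraically closed base field of characteristic $0$ (\cite[XII, XIII]{SGA1}).
\item[(R2)] The map $\HH^i(V,\Lambda)\to\HH^i(V_C^{\an},\Lambda)$ is bijective. A smooth separated quasi-compact rigid space over $C$ has finite cohomology groups with coefficients in $\Lambda$, and a closed polydisc has the cohomology of a point \cite[Chap.~3 and 6]{Hub}.
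\end{itemize}

\begin{lem}\label{lem-bundle}
Let $q:\mathcal Y\to\mathcal B$ be a map of locally spatial diamonds. Suppose that its pullback to any strictly totally disconnected $S\to\mathcal B$ is, locally on $S$, the closed unit polydisc over an untilt of $S$ over $C$.
\begin{enumerate}
\item The functor $q^*$ is fully faithful on finite \'etale covers. Its essential image consists of the covers which are trivial on all geometric fibres of $q$.
\item The map $q^*:\HH^i(\mathcal B,\Lambda)\to\HH^i(\mathcal Y,\Lambda)$ is bijective.
\end{enumerate}
\end{lem}

\begin{proof}
By (D3), it suffices to check full faithfulness when $\mathcal B=S$. The covers of $S$ are then split, and the assertion holds because every idempotent of a relative Tate algebra lies in the base ring.

Take a cover of $\mathcal Y$ which is trivial on the geometric fibres. After pullback to $S$, (D1) and (D2) show that it is trivial above an open and closed neighbourhood of each connected component of $S$. So it comes from a cover of $S$. Full faithfulness provides a descent datum, which is effective by (D3). This proves (1).

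For (2), we have $\mathrm Rq_*\Lambda=\Lambda$ by (D4) and (R2).
\end{proof}

\subsubsection{The space $T$}
Write $\Kb$ as an increasing union of finite Galois extensions $K_\nu/K$, $\nu\geq1$. Choose $\alpha_\nu$ with $\OO_{K_\nu}=\OO_K[\alpha_\nu]$, and let $P_\nu$ be its minimal polynomial. Choose $Q_\nu\in\OO_K[z]$ with $Q_\nu(\alpha_{\nu+1})=\alpha_\nu$. The following lemma is classical; see \cite{Del} and \cite{AS}.

\begin{lem}
The locus $\{v(P_\nu(z))\geq u+1\}$ in the affine line over $C$ is a finite disjoint union of closed discs. The disc $D_\nu$ which contains $\alpha_\nu$ also contains $\sigma\alpha_\nu$ for all $\sigma\in\Gamma_K^u$.
\end{lem}

\begin{proof}
Put $\eta(s)=\sum_\tau\min(s,v(\tau\alpha_\nu-\alpha_\nu))$, where $\tau$ runs over $\Gal(K_\nu/K)$. This function is strictly increasing, and
$$v(P_\nu(z))=\eta\big(\max_\tau v(z-\tau\alpha_\nu)\big).$$
Let $e'$ be the ramification index of $K_\nu/K$, and let $\varphi$, $\psi$ be its Herbrand functions. By \cite[IV, \S3, Lemme~3]{Ser} we have $\eta(s)=\varphi(e's-1)+1$. So the locus is the union of the discs $v(z-\tau\alpha_\nu)\geq(\psi(u)+1)/e'$. By definition of the upper numbering, $v(\sigma\alpha_\nu-\alpha_\nu)\geq(\psi(u)+1)/e'$ for $\sigma\in\Gamma_K^u$.
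\end{proof}

The polynomial $P_{\nu+1}$ divides $P_\nu\circ Q_\nu$ in $\OO_K[z]$. As $D_{\nu+1}$ is connected, $Q_\nu$ maps it into $D_\nu$. We define
$$T=\varprojlim_\nu D_\nu .$$
By (D2), this is a spatial diamond over $C$. It is connected, since every open and closed subset comes from some $D_\nu$. Each $\sigma\in\Gamma_K^u$ gives a $C$-point $t_\sigma=(\sigma\alpha_\nu)_\nu$ of $T$.

\subsubsection{Two untilts}
Let $S=\Spa(R,R^+)$ be an affinoid perfectoid space of characteristic $p$ over $T$. It comes with an untilt $(R_1,R_1^+)$ over $C$, that is, with a map $j_1:C^\flat\to R$. It also comes with elements $z_\nu\in R_1^+$ such that
$$Q_\nu(z_{\nu+1})=z_\nu,\qquad P_\nu(z_\nu)\in\pi^{u+1}R_1^+ .$$
The rule $\alpha_\nu\mapsto z_\nu$ thus defines a map of $\OO_K$-algebras
$$\phi:\OO_C\to R_1^+/\pi^{u+1}.$$
Reducing modulo $\pi$ and taking the inverse limit along Frobenius, we get a map $j_2:\OO_{C^\flat}\to R^+$. It is linear over the residue field $k$ of $K$. The limit formula for the map $\sharp_1:R\to R_1$ gives
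\begin{equation}\label{eq-sharp}
j_2(z)^{\sharp_1}\equiv\phi(z^\sharp)\bmod\pi^{u+1}\qquad(z\in\OO_{C^\flat}).
\end{equation}

Choose $\pi^\flat\in\OO_{C^\flat}$ with $(\pi^\flat)^\sharp=\pi$, and put $\varpi_i=j_i(\pi^\flat)$. By \eqref{eq-sharp} we have $\varpi_2^{\sharp_1}\equiv\pi\bmod\pi^{u+1}$. Since $u>0$, the quotient $\varpi_2/\varpi_1$ is a unit of $R^+$. So $j_2$ extends to a continuous map $C^\flat\to R$, which defines a second untilt $(R_2,R_2^+)$ over $C$. Moreover, $j_2(z)/j_1(z)$ is a unit of $R^+$ for every nonzero $z\in C^\flat$, as one sees by raising $z$ to a suitable power. The construction is functorial, so it gives two maps $j_1,j_2:T\to\Spa C^\flat$.

Put $W=W(R^+)\otimes_{W(k)}\OO_K$. We have $R_i^+=W/\xi_i$ with $\xi_i=\pi-[\varpi_i]$, and the image of $[z]$ in $R_i^+$ is $z^{\sharp_i}$ (see \cite{FF}). For rational $b>0$, let $\varpi^b$ be the image under $j_1$ of an element of $C^\flat$ of valuation $b$. Then $[\varpi^b]$ generates the ideal $\pi^bR_i^+$ for both values of $i$.

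\begin{lem}\label{lem-ideal}
We have $(\xi_1,[\varpi^{u+1}])=(\xi_2,[\varpi^{u+1}])$ in $W$.
\end{lem}

\begin{proof}
By \eqref{eq-sharp}, $\xi_2=c\,\xi_1+c'[\varpi^{u+1}]$ for some $c,c'\in W$. Reducing modulo $\pi$, we find that the image of $c$ in $R^+$ is congruent to $\varpi_2/\varpi_1$ modulo $\varpi^u$. This image is a unit, so $c$ is a unit.
\end{proof}

Since $a\leq u+1$, we obtain an identification of $\OO_K$-algebras
$$\overline R:=R_1^+/\pi^a=R_2^+/\pi^a .$$

We need a multiplicative version as well. Assume that $S$ is strictly totally disconnected. Then the maps $\sharp_i:R^\times\to R_i^\times$ are surjective. The kernel of $R^\times\to R_i^\times/(1+\pi^aR_i^+)$ consists of the units $z$ of $R^+$ with $[z]=1$ in $\overline R$, so it does not depend on $i$. This gives an identification
$$\overline M:=R_1^\times/(1+\pi^aR_1^+)=R_2^\times/(1+\pi^aR_2^+).$$
Elements $f_i\in R_i^+\cap R_i^\times$ with the same class in $\overline M$ have the same image in $\overline R$. The converse holds for units of $R_i^+$.

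\begin{lem}\label{lem-const}
Let $c\in\OO_K^\times$ in the good case, or $c\in K^\times$ in the semistable case. The images of $c$ in $R_1^\times$ and in $R_2^\times$ have the same class in $\overline M$.
\end{lem}

\begin{proof}
For units this holds because $\overline R$ is an $\OO_K$-algebra. It remains to treat $c=\pi$ when $a=u$. We have $\varpi_1^{\sharp_1}=\pi$. By Lemma \ref{lem-ideal}, the image of $\xi_1$ in $R_2^+$ is divisible by $\pi^{u+1}$. Hence $\varpi_1^{\sharp_2}\in\pi(1+\pi^uR_2^+)$.
\end{proof}

\subsubsection{The correspondence}
Let $\cV_i\to\cU_i$ be the pullback of $V_C^{\an}\to U_C^{\an}$ along $j_i:T\to\Spa C^\flat$. The points of $\cU_i$ above $S\to T$ are the elements of $U^{\an}(R_i,R_i^+)$. We regard $T$ as a space over $C$ through $j_1$, so that $\cU_1=U_C^{\an}\times T$ and $\cV_1=V_C^{\an}\times T$.

Let $S$ be strictly totally disconnected. We call $y_1\in\cU_1(S)$ and $y_2\in\cU_2(S)$ \emph{close} if, locally on $S$, there is a chart $\cW$ such that:
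\begin{enumerate}
\item $y_i\in\cW(R_i^+)$, and $y_1$, $y_2$ have the same image in $\cW(\overline R)$;
\item $t_j(y_1)$ and $t_j(y_2)$ have the same class in $\overline M$ for $1\leq j\leq d$.
\end{enumerate}
In the semistable case, condition (2) then also holds for $j=0$, by Lemma \ref{lem-const} and the relation $t_0\cdots t_r=\pi$. By the last paragraph of \ref{sec-models}, the definition is therefore independent of the chart in both cases.

\begin{prop}\label{prop-corr}
The close pairs are the points of an open subdiamond $\cZ\subseteq\cU_1\times_T\cU_2$. Let $q_i:\cZ\to\cU_i$ be the projections.
\begin{enumerate}
\item The pullback of $q_1$ to a strictly totally disconnected $S\to\cU_1$ is, locally on $S$, a polydisc $\Delta_a(y)\subseteq U_{R_2}^{\an}$.
\item The pair $(x,x)$ is a section of $\cZ\to T$.
\item For $\sigma\in\Gamma_K^u$, the fibres of $\cU_1$ and $\cU_2$ at $t_\sigma$ are both $U_C^{\an}$. The fibre of $\cZ$ contains the diagonal, and the fibre of $\cV_2$ is $(\sigma^*V)_C^{\an}$.
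\end{enumerate}
\end{prop}

\begin{proof}
Let $y_1\in\cU_1(S)$. Working locally on $S$, we may assume that $y_1\in\cW(R_1^+)$. For $j\geq1$, write $t_j(y_1)=s_j^{\sharp_1}$ with $s_j\in R^+\cap R^\times$, and put $\tau_j=s_j^{\sharp_2}$. Put $\tau_0=\pi/(\tau_1\cdots\tau_r)$. In the good case $\tau_0=\pi$. In the semistable case, $\tau_0$ has the same class in $\overline M$ as $t_0(y_1)$, by Lemma \ref{lem-const}.

In both cases, each $\tau_j$ lies in $R_2^+$ and has the same image in $\overline R$ as $t_j(y_1)$. Since the chart is \'etale, there is a unique $y\in\cW(R_2^+)$ with coordinates $\tau_j$ and with the same image as $y_1$ in $\cW(\overline R)$. A point of $\cU_2$ is close to $y_1$ if and only if it lies in $\Delta_a(y)$, and this remains true after base change on $S$. Closeness is thus a pointwise condition, and it is open by (D1). This proves the first assertion and (1).

Part (2) follows from Lemma \ref{lem-const}, applied to the $t_j(x)$.

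At the point $t_\sigma$, the map $\phi$ is the reduction of $\sigma$, so $j_2$ is the automorphism $\sigma$ of $C^\flat$. Therefore $\xi_2=\sigma(\xi_1)$ generates the same ideal as $\xi_1$. We get $R_2=R_1=C$ as $K$-algebras, and the structure map $C\to R_2$ is $\sigma$. Since $U$ is defined over $K$, this gives (3).
\end{proof}

The cover $V$ is $a$-split, so $q_2^*\cV_2$ is trivial on the geometric fibres of $q_1$. Here we use that the finite \'etale covers of a polydisc over $\Spa(C',C'^+)$ do not depend on $C'^+$. By Lemma \ref{lem-bundle}, there is a finite \'etale cover $\cV'\to\cU_1$ with an isomorphism
\begin{equation}\label{eq-transport}
q_1^*\cV'\simeq q_2^*\cV_2 .
\end{equation}
Restricting \eqref{eq-transport} to the section $(x,x)$ gives a framing $x^*\cV'\simeq V_x\times T$. Restricting it to the diagonal above $t_\sigma$ gives an isomorphism of framed covers
\begin{equation}\label{eq-fibre}
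\cV'_{t_\sigma}\simeq(\sigma^*V)_C^{\an}.
\end{equation}

\subsubsection{Rigidity}

\begin{prop}\label{prop-rigid}
There is a unique isomorphism $\cV_1\simeq\cV'$ of framed covers of $\cU_1$.
\end{prop}

\begin{proof}
The set $\mathcal H$ of continuous homomorphisms $\Pi\to\mathfrak S(V_x)$ is finite. For $\rho\in\mathcal H$, let $V_\rho$ be the corresponding framed cover of $U_C^{\an}$. Let $\widetilde V\to U_C^{\an}$ be a connected finite Galois cover which trivializes all the $V_\rho$.

Call a connected quasi-compact open $\Omega\subseteq U_C^{\an}$ \emph{large} if it contains $x$ and its preimage in $\widetilde V$ is connected. The image of a connected quasi-compact open of $\widetilde V$ containing the whole fibre at $x$ is large. So $U_C^{\an}$ is an increasing union of a sequence of large opens. If $\Omega$ is large, the restrictions to $\Omega$ of the framed covers $V_\rho$ are pairwise non-isomorphic. This remains true over any extension of $C$, since connected rigid spaces over $C$ are geometrically connected.

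Fix a large $\Omega$ and a surjection $S\to T$ with $S$ strictly totally disconnected. Let $s=\Spa(C',C'^+)$ be a connected component of $S$. By (R1), the framed cover $\cV'_s$ is isomorphic to $V_\rho\times s$ for a unique $\rho=\rho(s)$ in $\mathcal H$. Here again $C'^+$ plays no role.

By (D2), the restriction of this isomorphism to $\Omega\times s$ extends to a framed isomorphism on $\Omega\times S'$, for an open and closed neighbourhood $S'$ of $s$. As $\Omega$ is large, $\rho$ is constant on $S'$. Thus $\rho$ is a locally constant function on $|S|$. Its value is unchanged by extension of the geometric point, so it factors through $|T|$. By (D1) and the connectedness of $T$, it is constant. By \eqref{eq-fibre} for $\sigma=1$, its value is the monodromy of $V$.

We have shown that the framed covers $\cV_1$ and $\cV'$ are isomorphic on $\Omega\times S$, locally on $S$. Such isomorphisms are unique over any base, because $\Omega$ is geometrically connected and contains $x$. They therefore glue, descend to $\Omega\times T$, and are compatible as $\Omega$ grows.
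\end{proof}

\subsubsection{End of the proof}
Take the fibre at $t_\sigma$ of the isomorphism of Proposition \ref{prop-rigid}. By \eqref{eq-fibre} and (R1), we obtain an isomorphism of framed covers $f_\sigma:V\to\sigma^*V$. This is part (1) of Theorem \ref{thm-split}. Let $g_\sigma:V\to V$ be the composite of $f_\sigma$ with the projection.

By \eqref{eq-transport} and Proposition \ref{prop-rigid}, we may identify $q_1^*\cV_1$ with $q_2^*\cV_2$. Call this diamond $\mathcal Y$, and let $r_1:\mathcal Y\to\cV_1$ and $r_2:\mathcal Y\to\cV_2$ be the projections. The map $r_1$ is a base change of $q_1$, so it induces a bijection on cohomology by Lemma \ref{lem-bundle}.

Let $c\in\HH^i(V,\Lambda)=\HH^i(V_C^{\an},\Lambda)$, and let $c_2$ be its pullback to $\cV_2$. There is a unique class
$$c_1\in\HH^i(V_C^{\an}\times T,\Lambda)\qquad\text{with}\qquad r_1^*c_1=r_2^*c_2 .$$
Restrict this identity to the part of $\mathcal Y$ lying over the diagonal above $t_\sigma$. We find that the fibre of $c_1$ at $t_\sigma$ is $g_\sigma^*c$. In particular, its fibre at $t_1$ is $c$.

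Let $\Omega'\subseteq V_C^{\an}$ be a quasi-compact open. By (D4), the $i$-th direct image of $\Lambda$ along $\Omega'\times T\to T$ is the constant sheaf with value $\HH^i(\Omega',\Lambda)$. The class $c_1$ defines a section of this sheaf, and this section is constant because $T$ is connected. So $g_\sigma^*c$ and $c$ have the same restriction to $\Omega'$.

Finally, let $\Omega'$ run through an increasing sequence exhausting $V_C^{\an}$. All the cohomology groups of the $\Omega'$ are finite by (R2), so the Mittag-Leffler condition gives
$$\HH^i(V_C^{\an},\Lambda)=\varprojlim\HH^i(\Omega',\Lambda).$$
Hence $g_\sigma^*c=c$, which is part (2) of Theorem \ref{thm-split}. \qed

\end{document}
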